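\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Oh{{\mathcal O}}
\newcommand\g{{\mathfrak g}}
\newcommand\h{{\mathfrak h}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Ve{\operatorname{Vec}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}

\title{Determining a Stein Manifold\\ from Its Abstract Automorphism Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ and $Y$ be Stein manifolds, each with a faithful holomorphic action of some connected complex reductive group of dimension at least two. We prove that if their groups of holomorphic automorphisms are isomorphic as abstract groups, then $X$ and $Y$ are biholomorphic or antibiholomorphic. No homogeneity is required, and the statement is false for reductive groups of dimension one. No action on $Y$ is needed if $\dim Y\le\dim X$, or if $Y$ is affine algebraic or Oka. We obtain the same result for the hypersurfaces $xy=p(z)$, where its algebraic analogue fails. The proof rests on an automatic continuity theorem for centralizers of finite cyclic subgroups.
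\end{abstract}

\section{Introduction}

Three algebraic structures are attached to a complex manifold $X$: the ring $\Oh(X)$ of holomorphic functions, the semigroup of holomorphic endomorphisms, and the group $\Aut(X)$ of holomorphic automorphisms. A biholomorphic or antibiholomorphic map, in short an \emph{(anti-)biholomorphic} map, induces isomorphisms of all three. We ask whether $X$ can be recovered from $\Aut(X)$, taken without any topology. All manifolds below are connected, and all actions of complex Lie groups are holomorphic.

\subsection{Earlier Work}

It is classical that a Stein manifold is determined by its algebra of functions \cite{Fo}. L.~Rubel asked the corresponding question for the semigroup. A.~Hinkkanen \cite{Hi} found plane domains for which the answer is negative. Positive answers are due to A.~Eremenko \cite{Er} for Riemann surfaces with non-constant bounded holomorphic functions, to S.~Merenkov \cite{Me} for bounded domains in $\C^n$, and to G.~Buzzard and S.~Merenkov \cite{BM} for $\C^n$. R.~Andrist \cite{An} treated Stein spaces containing a properly embedded line; see also \cite{AZ}. All these proofs start from the constant maps, which represent the points inside the semigroup. A group contains no constant maps. For groups of homeomorphisms and diffeomorphisms, J.~Whittaker \cite{Wh} and R.~Filipkiewicz \cite{Fi} locate the points with elements of small support, and these are not available either.

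Buzzard and Merenkov \cite{BM} recorded the question for the abstract group as open already for $X=\C^n$. P.~Ahern and W.~Rudin \cite{AR} had shown that the groups $\Aut(\C^n)$ are pairwise non-isomorphic. The characterizations of $\C^n$ by A.~Isaev and N.~Kruzhilin \cite{Is,IK}, and of $\C^k\times(\C^*)^l$ by A.~Kodama and S.~Shimizu \cite{KS}, assume an isomorphism of \emph{topological} groups and manifolds of equal dimension. In the algebraic category, the abstract group of regular automorphisms determines affine space (S.~Cantat, A.~Regeta and J.~Xie \cite{CRX}) and, up to a field automorphism, every smooth affine spherical variety other than a torus (A.~Regeta and I.~van Santen \cite{RS}).

\subsection{Statement of the Theorems}

A manifold is \emph{Liouville} if every plurisubharmonic function on it that is bounded above is constant. Smooth affine varieties and Oka manifolds are Liouville. We compare $X$ with Stein manifolds $Y$ such that
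\begin{equation}\label{E:Y}
\dim Y\le\dim X,\quad\text{or}\quad Y\text{ is Liouville.}
\end{equation}

\begin{theorem}\label{T:Main}
Let $X$ be a Stein manifold with a faithful action of a connected complex reductive group of dimension at least two. Let $Y$ be a Stein manifold satisfying \eqref{E:Y}. If $\Aut(X)$ and $\Aut(Y)$ are isomorphic as abstract groups, then $X$ and $Y$ are (anti-)biholomorphic.
\end{theorem}

Taking for $X$ the manifold of larger dimension, we get the following.

\begin{corollary}
On the class of Stein manifolds admitting such an action, the abstract automorphism group is a complete invariant of the (anti-)biholomorphic type.
\end{corollary}

In dimensions two and higher this class contains $\C^n$, the tori $(\C^*)^n$, all connected linear algebraic groups, and all affine homogeneous spaces of connected reductive groups. The manifolds need not be algebraic or have a dense orbit. For instance, $Z\times\C^2$ is in the class for every Stein manifold $Z$. The Appendix shows that the bound two in Theorem~\ref{T:Main} is sharp. The method still covers many manifolds with an action of $\C^*$.

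\begin{theorem}\label{T:Ex}
The conclusion of Theorem~\ref{T:Main} also holds if
\begin{enumerate}
\item $X=\{(x,y,z)\in\C^2\times\C^r:\ xy=p(z)\}$, where $r\ge1$ and $p$ is an entire function with $dp\neq0$ at every zero of $p$; or
\item $X=Z\times\C^*$, where $Z$ is a Stein manifold with a non-zero complete holomorphic vector field.
\end{enumerate}
\end{theorem}

For generic polynomials $p$ in one variable of degree at least 3, the surfaces $xy=p(z)$ have isomorphic groups of algebraic automorphisms; see \cite{LR}. Their second Betti number is $\deg p-1$. So by Theorem~\ref{T:Ex} the holomorphic groups are different when the degrees are different.

We do not know whether \eqref{E:Y} can be omitted. We also do not claim that the given isomorphism is a conjugation on the whole group.

\subsection{Outline}

Section~\ref{S:Back} introduces a class of $\C^*$-actions, which we call rich. In Section~\ref{S:Top} we show that an abstract isomorphism is continuous, up to a finite ambiguity, on the centralizer of a large finite subgroup of $\C^*$. The proof adapts the separating space and the gliding hump of automatic continuity theory \cite{Si}, and it uses closedness of centralizers as R.~Kallman does in \cite{Ka}. Section~\ref{S:Lie} passes to real Lie algebras of vector fields. Section~\ref{S:Lin} recovers the complex structure by a dimension count in the spirit of A.~Kolmogorov \cite{Ko}. In Section~\ref{S:Psi} we construct a biholomorphic map $\psi$ between dense open subsets of $X$ and $Y$. (For the Lie algebra of all holomorphic fields, reconstruction of a Stein manifold is due to J.~Grabowski \cite{Gr}.) Section~\ref{S:Ext} extends $\psi$. There we multiply complete fields by their first integrals, a device that is also basic in \cite{CRX,RS}. The two theorems are deduced in Section~\ref{S:Pr}.

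\section{Background and Preliminaries}\label{S:Back}

\subsection{Flows}

Each Stein manifold $X$ is regarded as a closed submanifold of a Euclidean space, and $|\cdot|_K$ is the supremum norm on a compact set $K$. The space $\Ve(X)$ of holomorphic vector fields and the group $\Aut(X)$ carry the topology of locally uniform convergence. The group is Polish, that is, separable and completely metrizable. A continuous bijective homomorphism of Polish groups is a homeomorphism \cite{Ke}. Hence so is an isomorphism with closed graph.

We write $e^{\tau V}$ for the local flow of $V\in\Ve(X)$. The field is \emph{$\R$-complete} if the flow exists for all real $\tau$, and \emph{complete} if it exists for all complex $\tau$. The latter means that $V$ and $iV$ are both $\R$-complete. The continuous homomorphisms $\R\to\Aut(X)$ are exactly the flows of $\R$-complete fields \cite{BoM}. A \emph{first integral} of $V$ is a function $a\in\Oh(X)$ with $Va=0$. If $V$ is complete and $a$ is a first integral, then $aV$ is complete.

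\begin{fact}[{\cite[Section 4.8]{F2}}]\label{F:AL}
Let $V$ lie in the real Lie algebra generated by a family of $\R$-complete fields on a complex manifold, and let $\tau>0$. On its domain of definition, $e^{\tau V}$ is a locally uniform limit of finite compositions of real-time flow maps of fields from the family.
\end{fact}

\begin{fact}[\cite{F1}]\label{F:Li}
On a Liouville Stein manifold every $\R$-complete field is complete.
\end{fact}

\subsection{Actions of $\C^*$}

Let $T=\C^*$ act faithfully on a Stein manifold $X$, with generating field $\theta$. We regard $T$ as a subgroup of $\Aut(X)$ and denote by $\mu_m\subset T$ the group of $m$-th roots of unity. A holomorphic function $a$, or field $W$, is \emph{homogeneous of degree $k$} if $\theta a=ka$, respectively $[\theta,W]=kW$. It is then $\mu_m$-invariant for every $m$ dividing $k$. Every holomorphic function is the locally uniform sum of its homogeneous components. Let $R$ be the ring of invariant functions and $F$ its field of fractions.

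\begin{fact}[\cite{Sn,HH}]\label{F:Q}
There are a normal Stein space $Q$ and an invariant holomorphic surjection $q:X\to Q$ with $\Oh_Q=(q_*\Oh_X)^T$. In particular, $\Oh(Q)=R$. Each fiber contains exactly one closed orbit, which lies in the closure of every orbit of the fiber. The image of a closed invariant set is closed.
\end{fact}

We call the action \emph{two-sided} if there are non-zero functions of positive and of negative degree. The degrees of non-zero functions then form a subgroup of $\Z$, and it is all of $\Z$ by faithfulness. Choose non-zero functions $u,v$ of degrees $1,-1$, and a non-zero $f\in R$ divisible by $uv$. Let $X^0\subset X$ and $Q^0\subset Q$ be the sets where $f\neq0$. Then
\begin{equation}\label{E:Triv}
(q,u):\ X^0\to Q^0\times\C^*
\end{equation}
is biholomorphic, and every function of degree $k$ belongs to $Fu^k$. A field is \emph{vertical} if it annihilates $R$.

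\begin{lemma}\label{L:Two}
For a two-sided action, $\theta$ does not vanish on any hypersurface, and every vertical field has the form $a\theta$ with $a\in\Oh(X)$. A non-zero complete field of degree $k\neq0$ is not vertical.
\end{lemma}

\emph{Proof.} Suppose that $\theta$ vanishes on a hypersurface, and linearize the action at a point of it. There is only one non-zero weight, so the degrees of functions cannot have both signs. This proves the first claim. By \eqref{E:Triv} a vertical field is proportional to $\theta$, and the coefficient extends across the zeros of $\theta$ by Hartogs' theorem. On each fiber $\C^*$ in \eqref{E:Triv}, a vertical field of degree $k$ equals $cu^{k+1}\partial_u$. For $k\ne0$ this field is complete only if $c=0$. $\Box$

\medskip
Let $N_+$ and $N_-$ be the common zero sets of all functions of positive, respectively negative, degree. If $x\in N_+$, expansion of the coordinate functions shows that $tx$ tends to a fixed point as $t\to\infty$. The same holds for $x\in N_-$ and $t\to0$. A family of homogeneous functions is \emph{sufficient} if it contains $R$, its members of positive degree have common zero set $N_+$, and those of negative degree have common zero set $N_-$.

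\begin{lemma}\label{L:Prop}
If every member of a sufficient family is bounded on a set $B\subset X$, then $B$ is relatively compact.
\end{lemma}

\emph{Proof.} Since $Q$ is Stein, $q(B)$ lies in a compact set $C$. If an open set $U$ meets the closed orbit over $c\in C$, then $q(X\setminus TU)$ is closed and misses $c$, by Fact~\ref{F:Q}. Hence there is a compact set $K$, invariant under the unit circle, with $q^{-1}(C)\subset T\cdot\operatorname{int}K$.

Suppose that a sequence $x_j\in B$ leaves every compact set. Write $x_j=t_jy_j$ with $y_j\in K$, $t_j>0$ and $|\log t_j|$ minimal. Passing to a subsequence and using symmetry, we may assume that $y_j\to y$ and $t_j\to\infty$. By minimality, $ty\notin\operatorname{int}K$ for $t>1$. All fixed points over $C$ lie in $\operatorname{int}K$, so $y\notin N_+$. Thus some member $a$ of degree $k>0$ has $a(y)\neq0$. Then $a(x_j)=t_j^ka(y_j)$ is unbounded, a contradiction. $\Box$

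\subsection{Three Identities}

For $h\in R$ and a field $W$ of degree $k\neq0$ we put
$$
h*W=\frac1k[h\theta,W]=hW-\frac1k(Wh)\theta.
$$
This is again a field of degree $k$. Let $h_1,h_2\in R$, and let $V$ have degree $l\ne-k$. The Leibniz rule gives
\begin{align}
h_1*(h_2*W)&=(h_1h_2)*W,\label{E:1}\\
[W,h*W]&=2(Wh)W-\frac1k(W^2h)\theta,\label{E:2}\\
\bigl(h*[W,V]-[h*W,V]\bigr)h&=\Bigl(1+\frac lk\Bigr)(Wh)(Vh).\label{E:3}
\end{align}
For the last one, note that $[h*W,V]$ differs from $h[W,V]-(Vh)W-\frac lk(Wh)V$ by a multiple of $\theta$.

\subsection{Rich Actions}

\begin{definition}\label{D:Rich}
A faithful action of $T$ on a Stein manifold $X$ is rich if there are non-zero complete homogeneous fields $W_+$ and $W_-$ with the following properties:
\begin{enumerate}
\item $W_+$ has a non-zero first integral $a_+$ of positive degree, and $W_-$ has a non-zero first integral $a_-$ of negative degree;
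\item the degree of $W_+$ and the degrees of its non-zero homogeneous first integrals generate $\Z$.
\end{enumerate}
\end{definition}

A rich action is two-sided, the fields $W_\pm$ are not vertical, and $\dim X\ge2$. We call $m\ge1$ \emph{admissible} if it is prime to the degrees of $a_+$ and $a_-$. Consider the fields $aW_\pm$, where $a$ is a non-zero homogeneous first integral of $W_\pm$. Let $\mathcal W_m$ be the set of those whose degree is a non-zero multiple of $m$. They are complete, $\mu_m$-invariant and not vertical.

\begin{lemma}\label{L:Deg}
Let $m$ be admissible. Then $\mathcal W_m$ contains multiples of $W_+$ with degrees tending to $+\infty$, and multiples of $W_-$ with degrees tending to $-\infty$. The degrees of the members of $\mathcal W_m$ generate $m\Z$.
\end{lemma}

\emph{Proof.} For the first claim take $a_\pm^jW_\pm$ with $j$ in a suitable residue class modulo $m$. The degrees of the non-zero homogeneous first integrals of $W_+$ form a semigroup, which contains all large multiples of its greatest common divisor $d$. The number $d$ is prime to $m$ and to the degree $e$ of $W_+$. Take a large $k$ with $k\equiv e\pmod d$ and $k\equiv0\pmod m$. Both $k$ and $k+dm$ are degrees of members of $\mathcal W_m$, and their greatest common divisor is $m$. $\Box$

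\section{Topology}\label{S:Top}

In Sections~\ref{S:Top}--\ref{S:Ext}, $X$ is an $n$-dimensional Stein manifold with a rich action. Let $G_m$ be the centralizer of $\mu_m$ in $\Aut(X)$.

\subsection{Conjugates of $T$}

\begin{lemma}\label{L:Cent}
Let $m$ be admissible. If $s\in\Aut(X)$ commutes with $gTg^{-1}$ for every $g\in G_m$, then $s\in\mu_m$.
\end{lemma}

\emph{Proof.} The map $s$ preserves each field in the closed linear span $E$ of $\{g_*\theta:g\in G_m\}$. The space $E$ is $G_m$-invariant, so it is stable under brackets with complete $\mu_m$-invariant fields. Let $W\in\mathcal W_m$ have degree $k$. Then $E$ contains $\theta$, $W$, and $h*W$ for all $h\in R$. As $W$ and $\theta$ are independent at a generic point, $s$ preserves the functions $h$ and $Wh$.

Thus, in the coordinates \eqref{E:Triv}, $s$ fixes $q$ and multiplies $u$ by a holomorphic function $\gamma$. Choosing $h$ with $0\ne Wh\in Fu^k$, we get $\gamma^k=1$. So $\gamma$ is constant, $s\in T$, and $s^k=1$. Lemma~\ref{L:Deg} now gives $s\in\mu_m$. $\Box$

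\subsection{Automatic Continuity}

\begin{theorem}\label{T:AC}
Let $\varphi$ be an abstract isomorphism of $\Aut(X)$ onto a Polish group $H$, and let $\ell$ be an admissible prime. For some power $m$ of $\ell$, the induced map $G_m/\mu_m\to\varphi(G_m)/\varphi(\mu_m)$ is a homeomorphism.
\end{theorem}

\emph{Proof.} The group $\varphi(G_m)$ is a centralizer, so it is closed in $H$, and both quotients are Polish. Put
$$
S_m=\{s\in G_m:\ g_j\to s\text{ and }\varphi(g_j)\to1\text{ for some sequence }g_j\in G_m\}.
$$
This is a normal subgroup of $G_m$. If $S_m\subset\mu_m$, the induced map has closed graph and we are done. Assume therefore that $S_m\not\subset\mu_m$ for every power $m$ of $\ell$.

We claim that for each such $m$ there is an element $\sigma\in T$, of order a power of $\ell$, such that
\begin{equation}\label{E:Unb}
\bigcup_{s\in S_m}s\sigma s^{-1}(U)\ \text{ is unbounded for every open }U\neq\emptyset.
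\end{equation}
By Lemma~\ref{L:Cent} and normality, some $s\in S_m$ does not commute with $T$. The commutators $sts^{-1}t^{-1}$, $t\in T$, form a non-constant connected family in $S_m$, so they do not all lie in $\mu_m$. We apply Lemma~\ref{L:Cent} again and conjugate the family by an element of $G_m$. This gives a holomorphic family $s_t\in S_m$ with $s_1=1$, in which some $s_{t_0}$ does not commute with $T$. By the identity theorem, $s_{t_0}$ fails to commute with some $\sigma\in T$ whose order is a power of $\ell$. For generic $x\in U$ the holomorphic map $t\mapsto s_t\sigma s_t^{-1}(x)$ on $\C^*$ is then non-constant, hence unbounded. This proves \eqref{E:Unb}.

Fix a non-empty relatively compact open set $U\subset X$ and a complete metric $d$ on $H$. Starting from $g_0=1$ and $m_1=\ell$, we construct automorphisms $g_j$, elements $\sigma_j\in T$, points $x_j\in U$, and increasing powers $m_j$ of $\ell$, such that
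$$
g_j\in g_{j-1}G_{m_j},\quad \sigma_j\in\mu_{m_{j+1}},\quad
d\bigl(\varphi(g_j),\varphi(g_{j-1})\bigr)<2^{-j},\quad
|g_j\sigma_jg_j^{-1}(x_j)|>j.
$$
Given $g_{j-1}$ and $m_j$, apply \eqref{E:Unb} to $g_{j-1}^{-1}(U)$. We obtain $\sigma_j$, $x_j$ and $s\in S_{m_j}$ for which the last inequality holds with $g_{j-1}s$ in place of $g_j$. This is an open condition on $s$. By the definition of $S_{m_j}$, it is satisfied by elements $s'\in G_{m_j}$ with $\varphi(s')$ arbitrarily close to $1$. We put $g_j=g_{j-1}s'$ for a suitable $s'$, and then choose $m_{j+1}$.

The sequence $\varphi(g_j)$ converges in $H$. Since $\varphi$ is onto, its limit is $\varphi(g)$ for some $g\in\Aut(X)$. For $i>j$ the element $g_j^{-1}g_i$ commutes with $\sigma_j$. Applying $\varphi$ and letting $i\to\infty$, we see that $g_j^{-1}g$ does too. Hence $|g\sigma_jg^{-1}(x_j)|>j$ for every $j$. This is impossible, because all $\sigma_j$ lie in the unit circle and all $x_j$ lie in $U$. $\Box$

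\section{Passing to Vector Fields}\label{S:Lie}

From now on $Y$ is a Stein manifold satisfying \eqref{E:Y}, and $\varphi:\Aut(X)\to\Aut(Y)$ is an abstract isomorphism. We call an admissible $m$ \emph{good} if, for sequences $g_j\in G_m$,
\begin{equation}\label{E:Good}
g_j\to1\ \Rightarrow\ \varphi(g_j)^m\to1,\qquad
\varphi(g_j)\to1\ \Rightarrow\ g_j^m\to1.
\end{equation}
Since $\mu_m$ is central in $G_m$, Theorem~\ref{T:AC} shows that every admissible prime has a good power. An admissible multiple of a good number is good.

Let $m$ be good, and let $V$ be an $\R$-complete $\mu_m$-invariant field on $X$. By \eqref{E:Good}, the one-parameter group $\varphi(e^{\tau V})=\varphi(e^{\tau V/m})^m$ is continuous. Thus
$$
\varphi(e^{\tau V})=e^{\tau V'},\qquad\tau\in\R,
$$
for a unique field $V'$ on $Y$. By symmetry, every $\R$-complete $\varphi(\mu_m)$-invariant field on $Y$ arises in this way. Let $\g\subset\Ve(X)$ and $\h\subset\Ve(Y)$ be the real Lie algebras generated by the fields $V$ and $V'$, respectively.

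\begin{lemma}\label{L:Lie}
The correspondence $V\mapsto V'$ extends to an isomorphism of real Lie algebras $\Phi:\g\to\h$, which is a homeomorphism.
\end{lemma}

\emph{Proof.} Let $\mathfrak k\subset\Ve(X\times Y)$ be the real Lie algebra generated by the pairs $(V,V')$. It suffices to show that for $(A,B)\in\mathfrak k$ we have $B\to0$ as $A\to0$, and conversely. Indeed, $\mathfrak k$ is then the graph of the required map. The two statements are symmetric, and we prove the first.

Let $L\subset Y$ be compact, let $L_1$ be a compact neighborhood of $L$, and let $\epsilon>0$ be small. By \eqref{E:Good} there are a compact set $K\subset X$ and $\delta>0$ such that
$$
g\in G_m,\quad|g-\mathrm{id}|_K<\delta\quad\Rightarrow\quad|\varphi(g)^m-\mathrm{id}|_{L_1}<\epsilon.
$$
Take $A$ so small that its flow exists on $K$ and satisfies $|e^{\tau A}-\mathrm{id}|_K<\delta$ for $0\le\tau\le1$. Suppose that the flow of $B$ exists on $L_1$ up to a time $\tau\le1$. By Fact~\ref{F:AL}, the time $\tau/m$ map of $(A,B)$ is a locally uniform limit of maps $(g,\varphi(g))$ with $g\in G_m$. The maps $\varphi(g)^m$ then tend to $e^{\tau B}$ on $L_1$, so
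$$
|e^{\tau B}-\mathrm{id}|_{L_1}\le\epsilon.
$$
The trajectories therefore stay in a compact set, and the estimate holds for all $\tau\in[0,1]$. If $\epsilon$ is small enough, Cauchy's inequalities give $|d(e^{\tau B})\xi-\xi|\le|\xi|/2$ for tangent vectors $\xi$ at points of $L$. From
$$
e^B(y)-y=\int_0^1d(e^{\tau B})B(y)\,d\tau
$$
we conclude that $|B|_L\le2\epsilon$. $\Box$

\medskip
We write $V'=\Phi(V)$ for all $V\in\g$. If $m$ is replaced by an admissible multiple, then $\g$ shrinks and $\Phi$ is replaced by its restriction.

\section{Complex Linearity}\label{S:Lin}

\subsection{A Dimension Count}

Let $\mathfrak c\subset\g$ be the subalgebra generated by the complete $\mu_m$-invariant fields. It is a complex Lie algebra.

\begin{lemma}\label{L:Count}
Let $M$ be a Stein manifold with $\dim M\le n$. Let $\Psi_1,\Psi_2:\mathfrak c\to\Ve(M)$ be $\R$-linear maps whose images commute with each other. If $\Psi=\Psi_1+\Psi_2$ is a homeomorphism onto its image, then $\Psi_1=0$ or $\Psi_2=0$.
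\end{lemma}

\emph{Proof.} Suppose that there are non-zero fields $\nu_i$ in the images of $\Psi_i$, and choose $y\in M$ where neither vanishes. In local coordinates with $\nu_2=\partial/\partial z_1$, the coefficients of every field $\Psi_1V$ are independent of $z_1$. The same applies to $\nu_1$ and $\Psi_2V$. Hence at most $Cr^{n-1}$ real linear conditions on $V$ force $\Psi V$ to vanish at $y$ to order $r$. Here and below, $C$ and $c$ denote positive constants independent of $r$ and $N$.

Choose a multiple $W\in\mathcal W_m$ of $W_+$ of positive degree, and $h\in R$ with $Wh\neq0$. Put $a=a_+^m$. By \eqref{E:Triv} there are $h_1,\dots,h_{n-1}\in R$ such that $h_1,\dots,h_{n-1},a$ are coordinates near some point. Let $K_0$ be a small closed polydisc in these coordinates on which $Wh$ has no zeros. For a polynomial $P=\sum_jP_j(z_1,\dots,z_{n-1})z_n^j$ of degree at most $N$, put
$$
V_P=\sum_jP_j(h_1,\dots,h_{n-1})*(a^jW)\in\mathfrak c.
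$$
Then $V_Ph=P(h_1,\dots,h_{n-1},a)\,Wh$. So the coefficients of $P$ are bounded by $C^N|V_P|_{K_0}$. It follows that for every compact $K\subset X$,
\begin{equation}\label{E:Bern}
|V_P|_K\le C_K^N|V_P|_{K_0}.
\end{equation}
The polynomials form a space of dimension at least $N^n/n!$. Thus for large $N$ there is $P\neq0$ such that $\Psi V_P$ vanishes at $y$ to an order $r\ge cN^{n/(n-1)}$.

Choose a compact $L\subset M$ with $|V|_{K_0}\le C|\Psi V|_L$ on $\mathfrak c$. Next choose a relatively compact domain $\Omega\supset L\cup\{y\}$, and a compact $K\subset X$ with $|\Psi V|_{\overline\Omega}\le C|V|_K$ on $\mathfrak c$. The Schwarz lemma near $y$ and the two constants theorem give $\kappa<1$, depending only on $y,L,\Omega$, with $|\Psi V_P|_L\le\kappa^r|\Psi V_P|_{\overline\Omega}$. Together with \eqref{E:Bern}, this yields
$$
0<|V_P|_{K_0}\le C^N\kappa^r|V_P|_{K_0}.
$$
Since $r/N\to\infty$, we have a contradiction. $\Box$

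\subsection{The Action of $T$ on $Y$}

The next lemma is the only place where \eqref{E:Y} is used.

\begin{lemma}\label{L:Lin}
The restriction of $\Phi$ to $\mathfrak c$ is complex linear or antilinear.
\end{lemma}

\emph{Proof.} Let $\Phi^\pm V=\frac12\bigl(\Phi V\mp i\Phi(iV)\bigr)$ be its linear and antilinear parts. For $V,W\in\mathfrak c$,
$$
4[\Phi^+V,\Phi^-W]=\Phi[V,W]+i\Phi(i[V,W])-i\Phi(i[V,W])-\Phi[V,W]=0.
$$
If $\dim Y\le n$, we apply Lemma~\ref{L:Count} to $\Phi^\pm$ and $M=Y$. If $Y$ is Liouville, then $\h$ is a complex algebra by Fact~\ref{F:Li}, so $\Phi^\pm$ take values in $\h$. In this case we apply Lemma~\ref{L:Count} to $\Phi^{-1}\Phi^\pm$ and $M=X$. $\Box$

\medskip
Which case occurs is decided by $\theta'$ and $(i\theta)'$, so it does not depend on $m$. In the antilinear case we replace $Y$ by the conjugate manifold, which has the same automorphisms. \emph{We assume from now on that $\Phi$ is complex linear on $\mathfrak c$.}

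Then $V'$ is complete whenever $V\in\g$ is complete. In particular, $t\mapsto\varphi(t)$ is a faithful holomorphic action of $T$ on $Y$, generated by $\theta'$. If $\g_k\subset\g$ and $\h_k\subset\h$ denote the subspaces of fields of degree $k$, then $\Phi(\g_k)=\h_k$.

The action on $Y$ is two-sided. To see this, choose homogeneous functions $b_1,\dots,b_d$ that are coordinates near a point of $Y$. For $W\in\mathcal W_m$, one of the functions $W'b_i$ is non-zero. By Lemma~\ref{L:Deg}, its degree can be made positive or negative.

\section{Construction of $\psi$}\label{S:Psi}

\subsection{Invariant Functions}

Let $R'$ be the ring of invariant functions on $Y$.

\begin{lemma}\label{L:Inv}
There is an isomorphism of $\C$-algebras $R\to R'$, $h\mapsto h'$, such that $(h\theta)'=h'\theta'$.
\end{lemma}

\emph{Proof.} Let $b\in R'$, and put $A_1=\Phi^{-1}(b\theta')$, $A_2=\Phi^{-1}(b^2\theta')$. Take $W\in\mathcal W_m$, of degree $k$, and consider the operator
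$$
\Lambda=(\operatorname{ad}A_1)^2-k\operatorname{ad}A_2
$$
on $\Ve(X)$. By \eqref{E:1} on $Y$, it vanishes on $\g_k$. The fields $A_i$ commute with $\theta$, so they map $R$ into $R$. Hence $\Lambda$ preserves the space of vertical fields. For $h\in R$, the field $hW$ differs from $h*W\in\g_k$ by a vertical field, and therefore $\Lambda(hW)$ is vertical. Thus
$$
\Lambda(h^2W)-2h\Lambda(hW)+h^2\Lambda(W)=2(A_1h)^2W
$$
is vertical. Since $W$ is not, $A_1h=0$ for all $h\in R$. By Lemma~\ref{L:Two}, $A_1\in R\theta$.

The field $W'$ is complete, so it is not vertical by Lemma~\ref{L:Two}. We may therefore interchange $X$ and $Y$, and we get $\Phi(R\theta)=R'\theta'$. This defines a complex linear bijection $h\mapsto h'$, with $(h*W)'=h'*W'$. By \eqref{E:1} we have $(h_1h_2)'*W'=(h_1'h_2')*W'$. Applying both sides to an invariant function that $W'$ does not annihilate, we obtain $(h_1h_2)'=h_1'h_2'$. $\Box$

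\medskip
This isomorphism does not depend on $m$. An isomorphism between the algebras of holomorphic functions on finite-dimensional Stein spaces is induced by a biholomorphic map \cite{Fo}. So we identify $R'$ with $R$, and write $q':Y\to Q$ for the quotient map. Now $\Phi$ commutes with all operations $W\mapsto h*W$.

\subsection{Homogeneous Functions}

\begin{lemma}\label{L:Psi}
There are a good $m$, a non-zero $f\in R$, and a $T$-equivariant biholomorphic map $\psi:X^0\to Y^0$ between the sets $\{f\neq0\}$, with the following properties:
\begin{enumerate}
\item $q'\circ\psi=q$;
\item $\psi$ and $\psi^{-1}$ pull back homogeneous holomorphic functions to meromorphic functions on $X$ and $Y$, respectively;
\item $\psi_*W=W'$ for all $W\in\g_k$, $k\neq0$.
\end{enumerate}
\end{lemma}

\emph{Proof.} Fix $h_0\in R$ with $W_+h_0\neq0$ and $W_-h_0\neq0$. Fix non-zero functions $u$ on $X$ and $u'$ on $Y$ of degree 1. For the moment, let $m$ be any good number.

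Let $\Sigma$ be the set of $k\neq0$ such that $Wh_0\neq0$ for some $W\in\g_k$. By \eqref{E:3}, $\Sigma\cup\{0\}$ is a subsemigroup of $m\Z$. By Lemma~\ref{L:Deg} it has elements of both signs and generates $m\Z$. Hence it equals $m\Z$.

Let $k\in\Sigma$. Identity \eqref{E:2}, applied to $h_0$, shows that $Wh_0=0$ if and only if $[W,h_0*W]=0$. The same holds on $Y$. So the maps
$$
\g_k\to Fu^k,\quad W\mapsto Wh_0,\qquad\text{and}\qquad \g_k\to Fu'^k,\quad W\mapsto W'h_0,
$$
have the same kernel. They are non-zero and $R$-linear with respect to $*$, and their targets are one-dimensional over $F$. Thus there is a unique $c_k\in F^*$ with
\begin{equation}\label{E:ck}
W'h_0/u'^k=c_k\,Wh_0/u^k,\qquad W\in\g_k.
\end{equation}
Comparing \eqref{E:3} on $X$ and on $Y$, we get $c_{k+l}=c_kc_l$ whenever $k,l,k+l\in\Sigma$. In particular, $c_k^2c_{-k}=c_{2k}c_{-k}=c_k$, so $c_kc_{-k}=1$. With $c_0=1$, the map $k\mapsto c_k$ is a homomorphism $m\Z\to F^*$.

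Take two coprime good numbers $m_1,m_2$. Their homomorphisms both extend the one for $m_1m_2$. As $m_1\Z+m_2\Z=\Z$, they are restrictions of a single homomorphism $k\mapsto c^k$, with $c\in F^*$.

Fix $m=m_1$. Choose $f$ so that \eqref{E:Triv} holds on both manifolds and $c$ is holomorphic without zeros on $Q^0$. Define $\psi$ by
$$
q'\circ\psi=q,\qquad(cu')\circ\psi=u.
$$
It is equivariant and has the first two properties. For $W\in\g$, let $\widetilde W$ be the pullback of $W'$ to $X^0$. The map $W\mapsto\widetilde W$ preserves brackets and degrees, and commutes with $*$. By \eqref{E:ck}, $\widetilde Wh_0=Wh_0$ for $W\in\g_k$, $k\neq0$.

It remains to show that $\widetilde W=W$. Each $\g_k$, $k\in\Sigma$, is spanned by fields with $Wh_0\neq0$, so we consider only these. Let $h\in R$. Applying the last equality to $[W,h*W]\in\g_{2k}$ and using \eqref{E:2}, we get
$$
(\widetilde Wh)(Wh_0)=(Wh)(Wh_0).
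$$
Hence $\widetilde W-W$ annihilates $R$. By linearity this holds for all homogeneous elements of $\g$ of non-zero degree.

Write $\widetilde W=W+\varepsilon\theta$, and put $b=Wh_0$, $S=[W,h_0*W]$. Then $\theta b=kb$, and \eqref{E:2} gives $Sh_0=2b^2$ and $\widetilde S=S+\varepsilon b\,\theta$. Since $[W,S]\in\g_{3k}$,
$$
0=[\widetilde W,\widetilde S]h_0-[W,S]h_0
=\varepsilon\,\theta(2b^2)-\varepsilon b\,\theta b=3k\varepsilon b^2.
$$
Therefore $\varepsilon=0$. $\Box$

\section{Proving that $\psi$ is Biholomorphic}\label{S:Ext}

We keep $m$ and $\psi$ from Lemma~\ref{L:Psi}. If $\psi$ and $\psi^{-1}$ both extend holomorphically, the extensions are mutually inverse by continuity.

\subsection{Special Functions}

A homogeneous function on $X$ or $Y$ is \emph{special} if it is a first integral of a non-zero complete homogeneous field whose degree is divisible by $m$. Invariant functions are special.

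\begin{lemma}\label{L:Spec}
If the special functions on $X$ form a sufficient family, then $\psi^{-1}$ extends to a holomorphic map $Y\to X$. If those on $Y$ do, then $\psi$ extends to a holomorphic map $X\to Y$.
\end{lemma}

\emph{Proof.} Let $a$ be a non-zero special function on $X$ of non-zero degree, and let $W$ be the corresponding field. For large $j$, the complete field $a^{mj}W$ lies in some $\g_k$ with $k\neq0$. By Lemma~\ref{L:Psi}, the fields $(a\circ\psi^{-1})^{mj}\psi_*W$ are holomorphic on $Y$ for all large $j$. Hence the meromorphic function $a\circ\psi^{-1}$ has no poles. For invariant $a$ this is clear.

By Lemma~\ref{L:Prop}, $\psi^{-1}(L\cap Y^0)$ is relatively compact for every compact $L\subset Y$. Riemann's extension theorem gives the first statement. The second is proved in the same way, because $\Phi(\g_k)=\h_k$. $\Box$

\subsection{A Criterion}

\begin{theorem}\label{T:Crit}
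Suppose that a rich action on $X$ satisfies the following conditions:
\begin{enumerate}
\item[(a)] the first integrals of $W_+$ of positive degree have common zero set $N_+$, and those of $W_-$ of negative degree have common zero set $N_-$;
\item[(b)] no irreducible hypersurface in $N_+\cup N_-$ is tangent to both $W_+$ and $W_-$.
\end{enumerate}
Let $Y$ be a Stein manifold satisfying \eqref{E:Y}, and let $\varphi:\Aut(X)\to\Aut(Y)$ be an abstract isomorphism. Then there is an (anti-)biholomorphic map $\psi:X\to Y$ with $\varphi(t)=\psi\circ t\circ\psi^{-1}$ for all $t\in T$.
\end{theorem}

\emph{Proof.} Homogeneous first integrals of $W_\pm$ are special, by Lemma~\ref{L:Deg}. So (a) and Lemma~\ref{L:Spec} show that $\psi^{-1}$ extends to a holomorphic map $\pi:Y\to X$. By continuity, $q\circ\pi=q'$, and $\pi$ takes the flow of $W'$ to the flow of $W$ for each $W\in\mathcal W_m$.

Let $b$ be a homogeneous function on $Y$. We claim that $b\circ\psi$ has no poles. By symmetry we may assume that its degree is $-k<0$. If $a\in\Oh(X)$ has degree $l>0$, then $(a\circ\pi)^kb^l\in R$, so $a^k(b\circ\psi)^l$ is holomorphic. Hence any component $D$ of the polar set lies in $N_+$. It is also a component of $\{f=0\}$.

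By (b), one of the fields $W_\pm$ is not tangent to $D$. Its trajectories through $D$ fill an open set, so none of its non-zero first integrals vanishes identically on $D$. Thus some $W\in\mathcal W_m$ is transversal to $D$ at a smooth point $x$ of $\{f=0\}$. For small $\tau>0$ we have $e^{\tau W}(x)\in X^0$, and the map
$$
\psi_1=e^{-\tau W'}\circ\psi\circ e^{\tau W}
$$
is holomorphic near $x$. It satisfies $\pi\circ\psi_1=\mathrm{id}$. Since $\pi^{-1}(X^0)=Y^0$, it coincides with $\psi$ at the points of $X^0$ near $x$. So $b\circ\psi$ is holomorphic at $x$, a contradiction.

The claim is proved. Now Lemma~\ref{L:Prop} on $Y$ and Riemann's theorem show that $\psi$ extends to $X$. $\Box$

\section{Proof of Theorems \ref{T:Main} and \ref{T:Ex}}\label{S:Pr}

A connected reductive group of dimension at least two either contains $(\C^*)^2$, or is $SL_2(\C)$ or $PSL_2(\C)$. We treat these cases separately.

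\subsection{Tori of Rank Two}

Let $\mathbb T=(\C^*)^2$ act faithfully on $X$. Every holomorphic function is a convergent sum of weight functions. The weights of non-zero weight functions form a semigroup $\Gamma\subset\Z^2$, which generates $\Z^2$ by faithfulness.

This semigroup contains a primitive vector. Indeed, each of the vectors $(\pm1,0)$, $(0,\pm1)$ is a difference of elements of $\Gamma$. So some non-zero $v\in\Gamma$ has all four of its lattice neighbors in $\Gamma$. Then $Nv+w\in\Gamma$ for every $w\in\Z^2$ and all large $N$. If $w$ completes the primitive vector in the direction of $v$ to a basis of $\Z^2$, then $Nv+w$ is primitive.

Let $\chi_+\in\Gamma$ be primitive, and let $\chi_-\in\Gamma$ be linearly independent of it. Choose a one-parameter subgroup $T\subset\mathbb T$ on which $\chi_+$ has degree 1 and $\chi_-$ has negative degree. Let $W_\pm$ span the Lie algebra of $\ker\chi_\pm$. These complete fields have degree 0 and annihilate the functions of weight $\chi_\pm$. So the action of $T$ is rich, and Lemma~\ref{L:Psi} provides $\psi$.

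Every weight function is annihilated by a non-zero field from the Lie algebra of $\mathbb T$, so it is special. Hence the special functions on $X$ form a sufficient family. The Lie algebra of $\mathbb T$ lies in $\mathfrak c$, and therefore $\varphi$ defines a faithful holomorphic action of $\mathbb T$ on $Y$. So the special functions on $Y$ form a sufficient family as well. By Lemma~\ref{L:Spec}, $\psi$ extends to a biholomorphic map.

\subsection{The Groups $SL_2$ and $PSL_2$}

Let $T$ be the diagonal torus of the group. Let $W_\pm$ generate the two root subgroups, and let their degrees be $\pm e$, where $e>0$. By the Peter--Weyl theorem, the finite-dimensional irreducible submodules span a dense subspace of $\Oh(X)$. Each of them has a basis $f_0,\dots,f_r$ with
$$
W_+f_0=0,\qquad W_+f_i=f_{i-1}\quad(i\ge1),\qquad\deg f_i=(r/2-i)e.
$$
The basis elements of degree $k$ span a dense subspace of the functions of degree $k$. Some submodule has $r>0$, which gives $a_+=f_0$ and $a_-=f_r$. The degree of every non-zero homogeneous function lies in the group generated by $e$ and the degrees of the functions $f_0$. By faithfulness this group is $\Z$. So the action is rich.

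To check (a) we use the classical transvectants
$$
\sum_{i=0}^{2j}(-1)^if_if_{2j-i},\qquad0\le j<r/2.
$$
They are first integrals of $W_+$, of positive degrees $(r-2j)e$. If they all vanish at $x$, induction on $j$ gives $f_j(x)=0$ for $j<r/2$. If this happens for every submodule, then $x\in N_+$. The case of $W_-$ is symmetric.

To check (b), let $D\subset N_+$ be a hypersurface tangent to both $W_\pm$. It is invariant under the whole group. The functions vanishing on $D$ form a submodule that contains every $f_0$ with $r>0$, and hence every non-trivial irreducible submodule. So $T$ fixes $D$ pointwise, contrary to Lemma~\ref{L:Two}. The same holds for $N_-$.

Thus Theorem~\ref{T:Crit} applies, and this completes the proof of Theorem~\ref{T:Main}. $\Box$

\subsection{Hypersurfaces and Products}

On $X=\{xy=p(z)\}$ let $t(x,y,z)=(tx,t^{-1}y,z)$. The set $\{p=0\}$ has at most countably many components. So there is a constant field $\partial$ on $\C^r$, $\partial\ne0$, such that $\partial p$ vanishes identically on none of them. The fields
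$$
W_+=x\partial+(\partial p)\frac{\partial}{\partial y},\qquad
W_-=y\partial+(\partial p)\frac{\partial}{\partial x}
$$
are tangent to $X$, complete, and of degrees $\pm1$. They have the first integrals $x$ and $y$, respectively, so the action is rich. Condition (a) holds because $N_+=\{x=0\}$ and $N_-=\{y=0\}$. Condition (b) holds because $W_-x=W_+y=\partial p$.

On $X=Z\times\C^*$ let $T$ act on the second factor, with coordinate $w$. Take for both $W_\pm$ the given complete field on $Z$, and put $a_\pm=w^{\pm1}$. The action is rich. Since $a_\pm$ have no zeros, the sets $N_\pm$ are empty, and (a) and (b) hold.

Theorem~\ref{T:Ex} now follows from Theorem~\ref{T:Crit}. $\Box$

\appendix
\section{An Action of $\C^*$ is not Enough}

Let $Z$ be the plane with four punctures, chosen so that $Z$ has no conformal automorphism except the identity. By Picard's theorem, holomorphic maps $\C^*\to Z$ are constant. Hence the automorphisms of $X=Z\times\C^*$ are the maps $(z,w)\mapsto(z,a(z)w^{\pm1})$, where $a$ has no zeros. Therefore
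$$
\Aut(X)\cong\bigl(\Z^4\times\Oh(Z)/2\pi i\Z\bigr)\rtimes\Z/2,
$$
with $\Z/2$ acting by inversion. As $\Oh(Z)$ is a rational vector space whose dimension is the continuum, this abstract group does not depend on $Z$. On the other hand, an (anti-)biholomorphic map between two such products induces one between the surfaces $Z$. So there are uncountably many inequivalent Stein surfaces with a free $\C^*$-action and the same abstract automorphism group.

The Stein assumption on $Y$ cannot be dropped either. If $C$ is a compact Riemann surface of genus at least 3 without non-trivial automorphisms, then $\C^2\times C$ is Liouville and has the same automorphism group as $\C^2$.

\end{document}
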